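\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,indentfirst}
\providecommand{\ve}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{On blow-up in the kinetic limit of a nearly-elastic gas}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A gas of $N$ particles on a line is considered, in which each collision has inelasticity $M/N$. We prove that, for random initial conditions, the gas is described as $N\to\infty$ by the kinetic equation of granular media, as long as the solution of this equation is bounded. We then show that smooth solutions of finite mass can become unbounded in finite time. This happens for every $M>0$, and for a set of initial data which is dense in $L^1$. Thus there is no critical mass for the kinetic equation, although the particle system cannot collapse when $M<1$.
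\end{abstract}

\section{Introduction}

Consider $N$ point particles of equal mass moving freely on a line. In a collision the momentum is preserved, and the relative velocity is reversed and multiplied by $1-2\ve$, $0<\ve<1/2$. It is convenient to exchange the labels of the two particles at each collision. Then the particles pass through one another, and when $x_i=x_j$ their velocities jump according to the rule
\begin{equation}\label{rule}
v_i\mapsto v_i+\ve(v_j-v_i),\qquad v_j\mapsto v_j+\ve(v_i-v_j).
\end{equation}
Let $\ve=M/N$, with $M$ fixed and $N$ large. Each particle receives many small kicks. If they can be averaged, the measure $\ve\sum_i\delta_{(x_i,v_i)}$ should be close to a density $f(t,x,v)$ of total mass $M$ such that
\begin{equation}\label{kin}
\partial_tf+v\partial_xf+\partial_v(F[f]f)=0,\qquad
F[f]=\int|w-v|(w-v)f(t,x,w)\,dw .
\end{equation}

This equation of granular media was obtained formally by McNamara and Young [10] and by Benedetto, Caglioti and Pulvirenti [4] (see also the survey [12]). In [4] it is solved locally in time, and globally for small compactly supported data. Local weak solutions for more general kernels are constructed in [1], and entropy bounds are discussed in [2]. Whether a solution of finite mass can blow up is the question studied by Carrillo, Shu, Wang and Xu [7]. They give numerical and heuristic arguments, and a blowing-up solution of infinite mass. To our knowledge this question has remained open, and so has the rigorous derivation of (\ref{kin}) from (\ref{rule}).

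The particle system has a singularity of its own, the inelastic collapse, in which infinitely many collisions occur in finite time. Benedetto and Caglioti [3] showed that for large $N$ collapse is impossible if $N\ve$ is below $\ln2$, and that it does occur if $N\ve$ is above $\pi$. This suggests that (\ref{kin}) has a critical mass, below which all solutions are regular.

We show that this is not so. \emph{For every $M>0$ there are smooth compactly supported data of mass $M$ for which the solution of (\ref{kin}) becomes unbounded in finite time. Such data are dense in $L^1$} (Theorem 5.1 and Corollary 5.1). We also show that \emph{up to the time of blow-up, equation (\ref{kin}) is the limit of the particle system} (Theorem 3.1).

Our approach has points in common with the work of Freidlin and Hu [8] on nearly-elastic systems with one or two degrees of freedom. There the limit $\ve\downarrow0$ is regularized by making the initial condition random, and the motion is split into a fast oscillation and a slow drift of the energy $H$. The drift obeys an equation of the form $\dot H=-cH/T(H)$, where $T(H)$ is the period. This is proved with an auxiliary function whose derivative along the elastic motion has $\delta$-functions at the walls ([8], Lemma 2.1). Random initial conditions, a similar decay of the energy and an auxiliary function with a jump also appear below, though not the branching studied in [8]. In our problem there are no walls and no potential well, and the gas has to supply both.

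Place a small dense cloud in a stream of faster particles. The stream slows down as it crosses the cloud, so it pushes the windward side harder than the lee side. Seen from the center of mass, this is an attraction, and \emph{its strength does not depend on the size of the cloud}. (Attraction by mutual shadowing is an old idea in physics, compare [11].) The particles of the cloud then oscillate with period $T(H)\sim\sqrt H$. The cloud itself serves as the wall: a fixed fraction of the energy is lost at each passage through it. So one expects $\dot H\approx-c\sqrt H$, and $H$ vanishes in finite time, however light the cloud is.

Section 2 contains the facts about (\ref{kin}) which we need, and in Section 3 we derive this equation. In Section 4 we prove the inequality $\dot H\le-c\sqrt H$ for a model problem in which the attraction is given. In Section 5 we reduce (\ref{kin}) to this model problem.

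\section{The averaged equation}

Let $f_0\ge0$ be smooth and compactly supported, with $f_0=0$ for $|v|\ge v^*$. By a solution on $[0,T)$ we mean a smooth function $f\ge0$ whose support is bounded on each compact time interval. Put $R[f]=\int|w-v|f(t,x,w)dw$, so that $\partial_vF[f]=-2R[f]$. The characteristics $Z=(X,V)$ satisfy $\dot X=V$, $\dot V=F[f](t,Z)$, and
\begin{equation}\label{rep}
f(t,Z(t))=f_0(Z(0))\exp\Big(2\int_0^tR[f](s,Z(s))\,ds\Big).
\end{equation}

We often use the following elementary \emph{maximum rule}. Let $\phi(t,z)$ and $\partial_t\phi$ be continuous, with $z$ in a compact set. Then $\max_z\phi(t,z)$ is locally Lipschitz, and for almost every $t$ its derivative equals $\partial_t\phi$ at any maximizing point. We apply it with $z$ labelling the characteristics which start in a given support.

\medskip
\textbf{Lemma 2.1} \textit{There is a unique maximal solution on an interval $[0,T^*)$, and it vanishes for $|v|>v^*$. If $T^*<\infty$, then $\sup_{t<T^*}\|f(t)\|_\infty=\infty$.}

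\medskip
\textit{Proof:} At a point of $\supp f(t)$ with the largest velocity $F[f]\le0$, and at a point with the smallest velocity $F[f]\ge0$. The maximum rule gives the bound on the velocities.

Local existence is standard (compare [4]). On a bounded range of $v$, the $C^k$ norms of $F[f]$ and $R[f]$ are at most $C_k\|f\|_{C^k}$. Define $f^{n+1}$ by the linear equation with the force $F[f^n]$, cut off for $|v|>v^*+1$. The iterates are bounded in $C^1$ on a time interval which depends only on $v^*$ and $\|f_0\|_{C^1}$. On this interval their higher norms satisfy linear inequalities, by the Leibniz rule and interpolation. The differences of iterates satisfy a linear inequality in the sup norm, which gives convergence and also uniqueness. Thus the solution continues as long as its $C^1$ norm is bounded.

Suppose that $T^*<\infty$ and that $f$ is bounded. Then $F=F[f]$ and $R=R[f]$ are bounded for $|v|\le v^*$. From (\ref{kin}),
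$$(\partial_t+v\partial_x+F\partial_v)R=-\partial_xF+G,\qquad
G=\int\sgn(w-v)\big(F(w)-F(v)\big)f(w)\,dw ,$$
and $G$ is bounded. The equations in variations along a characteristic are $\dot\xi=\zeta$, $\dot\zeta=\xi\,\partial_xF-2R\zeta$. For $\omega=\zeta+R\xi$ they become
$$\dot\xi=\omega-R\xi,\qquad \dot\omega=G\xi-R(\omega-R\xi).$$
The coefficients are bounded. Hence the differential of the flow is bounded on the support of $f$, in both directions of time. Differentiating (\ref{rep}), we get $\|\nabla f(t)\|_\infty\le C+C\int_0^t\|\nabla f(s)\|_\infty ds$. So the $C^1$ norm is bounded, which contradicts the maximality of $T^*$. $\blacksquare$

\section{Regularization by random initial conditions}

Let $M=\iint f_0>0$ and $\ve=M/N$. Let the initial points $z_i(0)=(x_i(0),v_i(0))$ be independent, with density $f_0/M$. The motion with a given finite sequence of collisions is a local diffeomorphism of the phase space. Hence, with probability one, the collisions occur one at a time and with nonzero relative velocity, up to the first time $\tau\le\infty$ at which they accumulate. By (\ref{rule}), $|v_i|\le v^*$. We take the velocities right continuous.

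The first lemma is a version of the criterion in [3]. Its proof uses the functional of Bony [6].

\medskip
\textbf{Lemma 3.1} \textit{If $\tau<\infty$, then at least $1/\ve$ particles converge to the same point as $t\uparrow\tau$. In particular, $\tau=\infty$ if $M<1$.}

\medskip
\textit{Proof:} For a group of $n$ particles which collide only with each other, put
$$B=\sum_{i<j}\sgn(x_i-x_j)(v_i-v_j),\qquad S=\sum_{i<j}|v_i-v_j|\ge|B| .$$
Both are constant between collisions. A collision with relative speed $\Delta$ increases $B$ by $(2-2\ve)\Delta$ and decreases $S$ by at most $2\ve(n-1)\Delta$. Taking all $N$ particles as the group, we see that $\sum\Delta<\infty$. So all positions and velocities have limits at $\tau$.

Join two particles if they collide infinitely often before $\tau$, and take a connected component with $n\ge2$ members. They have a common limiting position and velocity, and after some time $t_1<\tau$ they collide only with each other. For this group $B$ and $S$ tend to zero. Summing over its collisions after $t_1$, we get
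$$(2-2\ve)\sum\Delta=-B(t_1)\le S(t_1)\le2\ve(n-1)\sum\Delta .$$
Since $\sum\Delta>0$, this gives $n\ve\ge1$. $\blacksquare$

\medskip
Fix $T<T^*$. We compare $z_i$ with the characteristic $Z_i=(X_i,V_i)$ which has the same initial point. (Comparisons of this kind are known for other singular forces, see [5], [9].) The points $Z_i(t)$ are independent, with density $f(t)/M$. Put
$$X_{ij}=X_j-X_i,\qquad V_{ij}=V_j-V_i,\qquad d_{ij}=|Z_j(0)-Z_i(0)|,\qquad \eta=\sqrt{\ln N/N}.$$
In this section $c$ and $C$ depend only on $f$ and $T$.

The force is Lipschitz on $[0,T]$. Hence $|X_{ij}|+|V_{ij}|\ge cd_{ij}$ and $|\dot V_{ij}|\le Cd_{ij}$, and there is $l_0>0$ such that
\begin{equation}\label{transv}
|X_{ij}(s)|\le cd_{ij}/2\quad\Longrightarrow\quad|V_{ij}(t)|\ge cd_{ij}/4\ \text{ for }|t-s|\le l_0 .
\end{equation}
In particular, for $j\ne i$ and $0\le t-s\le l_0$, the function $X_{ij}$ has at most one zero in $(s,t]$. Let $I_{ij}(s,t)$ be the value of $V_{ij}$ at this zero, and let $I_{ij}(s,t)=0$ if there is none.

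\medskip
\textbf{Lemma 3.2} \textit{With probability at least $1-C/N$, for all $i$ and all $s,t\in[0,T]$:}

(a) \textit{$\ve\,\#\{j:|X_{ij}(t)|\le r\}\le Cr$ for all $r\ge\eta$;}

(b) \textit{$\ve\,\#\{j:d_{ij}\le\eta^{3/4}\}\le C\eta^{3/2}$;}

(c) \textit{$\big|\ve\sum_{j\ne i}I_{ij}(s,t)-V_i(t)+V_i(s)\big|\le C\eta$ if $0\le t-s\le l_0$.}

\medskip
\textit{Proof:} Condition on $Z_i(0)$, and first take $s,t,r$ on a grid of mesh $\eta$. Only bounded $r$ matter, so there are polynomially many events.

The spatial density of $f$ is bounded, so (a) follows from Hoeffding's inequality. In (b) the expected number is at most $CN\eta^{3/2}$. Since $N\eta^{3/2}\gg\ln N$, (b) follows from Chernoff's bound.

For (c), note that the mass which crosses the moving point $X_i(t)$ in time $dt$, with velocity in $dw$, is $|w-V_i|f(t,X_i,w)\,dw\,dt$. So the conditional expectation of $MI_{ij}(s,t)$ is $\int_s^tF[f](t',Z_i(t'))dt'=V_i(t)-V_i(s)$. The $I_{ij}$ are conditionally independent and bounded by $2v^*$, and Hoeffding's inequality applies again.

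The speeds are bounded, so (a) extends from the grid to all $t$ and $r$. A shift of $s$ or $t$ by at most $\eta$ changes only those terms in (c) for which $|X_{ij}|\le2v^*\eta$ at a grid time. By (a), (c) extends as well. $\blacksquare$

\medskip
\textbf{Theorem 3.1} \textit{For each $T<T^*$ there is $C$ such that, with probability at least $1-C/N$, we have $\tau>T$ and}
$$\max_i\sup_{t\le T}|z_i(t)-Z_i(t)|\le C\sqrt{\ln N/N}.$$
\textit{In particular, $\ve\sum_i\delta_{z_i(t)}$ converges weakly to $f(t)$, in probability.}

\medskip
\textit{Proof:} Assume (a)--(c). Let $K\ge2$ be a constant to be chosen, let $l=\min(l_0,1/K)$, and let $N$ be large. The constants $C$ below do not depend on $K$. Suppose that $\tau>s$ and that all $|x_i-X_i|$ and $|v_i-V_i|$ are at most $a$ at time $s$, where $a\ge\eta$ and $a=O(\eta)$.

Let $t\le\min(s+l,T)$ be such that $t<\tau$ and all $|v_i-V_i|\le Ka$ on $[s,t)$. Then $|x_i-X_i|\le2a$ on $[s,t]$. We have $v_i(t)-v_i(s)=\ve\sum_jJ_{ij}$, where $J_{ij}$ is the sum of the values of $v_j-v_i$ just before the collisions of $i$ and $j$ in $(s,t]$. We compare $J_{ij}$ with $I_{ij}=I_{ij}(s,t)$. If $|X_{ij}|>4a$ on all of $[s,t]$, both are zero. The other $j$ are of two kinds.

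Let $d_{ij}>\eta^{3/4}$. By (\ref{transv}), $|V_{ij}|\ge cd_{ij}/4>2Ka$ on $[s,t]$. So $X_{ij}$ and $x_j-x_i$ are strictly monotone, there is at most one collision, and $|J_{ij}|\le2v^*$. By (a), those $j$ for which $|X_{ij}|\le4a$ at $s$ or at $t$ contribute at most $Ca$ to $\ve\sum_j|J_{ij}-I_{ij}|$. For the remaining $j$, both $X_{ij}$ and $x_j-x_i$ have a zero, and the two zeros differ by at most $Ca/d_{ij}$. Since $|\dot V_{ij}|\le Cd_{ij}$, we get $|J_{ij}-I_{ij}|\le(2K+C)a$. These $j$ satisfy $|X_{ij}(s)|\le2v^*l$. By (a) they contribute at most $Cl(2K+C)a\le Ca$.

Let $d_{ij}\le\eta^{3/4}$. Denote by $\Theta$ the largest total variation of a particle velocity on $[s,t]$. It is finite because $t<\tau$. At successive collisions of $i$ and $j$ the relative velocity has opposite signs. Hence the sum of its absolute values over these collisions is at most $2\Theta+2v^*$. Using (b) and the previous paragraph, we find
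$$\Theta\le2v^*M+C\eta^{3/2}(2\Theta+2v^*),$$
so that $\Theta\le C$. Thus these $j$ contribute at most $C\eta^{3/2}\le Ca$.

Together with (c), this gives $|v_i(t)-V_i(t)|\le C_1a$, where $C_1\ge1$ does not depend on $K$. Take $K=2C_1$. By right continuity, the bound $Ka$ then persists for all $t\le\min(s+l,T)$ with $t<\tau$. If $\tau\le\min(s+l,T)$, Lemma 3.1 gives an $i$ and at least $1/\ve$ indices $j$ with $|X_{ij}(\tau)|\le4a$. This contradicts (a).

So we can repeat the argument from time $s+l$, with $Ka$ in place of $a$. Starting from $s=0$ and $a=\eta$, we reach $T$ in a number of steps which does not depend on $N$. The last statement follows from the law of large numbers for the $Z_i(t)$. $\blacksquare$

\section{A model problem: a self-attracting cloud}

Let $\kappa>0$, and let $\Phi$ be a smooth function on $[0,1]$ with $\alpha=\min\Phi'>0$ and $\int_0^1\Phi=0$. Consider a smooth, compactly supported probability density $\mu(t,x,v)$, $t_1\le t\le t_2$, such that $\int x\,d\mu=\int v\,d\mu=0$ and
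\begin{equation}\label{model}
\partial_t\mu+v\partial_x\mu+\partial_v(a\mu)=0,\qquad a=\kappa F-\Phi(m)+e .
\end{equation}
Here $F=F[\mu]$, and $m(t,x)$ is the mass of $\mu$ to the left of $x$. The smooth function $e$ satisfies $|e|\le\delta$ on $\supp\mu$. Note that $m$ is uniformly distributed on $[0,1]$ under $\mu$, and that $\partial_tm=-\int v\mu\,dv$. We measure the size of the cloud by
$$\Lambda(t)=\max_{\supp\mu(t)}(v^2+|x|)>0 .$$
In this section constants depend only on $\kappa$ and $\Phi$. A dot denotes the derivative along the characteristics of (\ref{model}), and a bar denotes the average with respect to $\mu$.

For $z=(x,v)$ and $z'=(x',v')$ put $r=x-x'$, $u=v-v'$ and $m'=m(t,x')$. The function
$$\rho(z,z')=\sqrt{u^2+\beta|r|},\qquad\beta=\alpha/64,$$
is a metric. Put
$$S(z)=\int\rho\,d\mu(z'),\qquad W(z)=\int|m-m'|\rho\,d\mu(z'),\qquad D(z)=\int|w-v|^3\mu(x,w)\,dw .$$
Since the mean velocity is zero, $|v|\le S(z)$. Exchanging $v$ and $w$ in the integral, we obtain
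\begin{equation}\label{sym}
\int vF\,d\mu=-\frac{\bar D}2,\qquad\Big|\int\chi F\,d\mu\Big|\le\frac{\bar D}2\sup|\partial_v\chi|
\end{equation}
for every locally bounded $\chi(x,v)$ which is Lipschitz in $v$.

\medskip
\textbf{Lemma 4.1} \textit{We have $S\le16W+16\bar S$ and $\bar S\le32\bar W$.}

\medskip
\textit{Proof:} Fix $z$ and $z'$. The points $z''$ for which $m''$ is at distance at least $1/8$ from both $m$ and $m'$ have measure at least $1/2$. Averaging the inequality $\rho(z,z')\le\rho(z,z'')+\rho(z',z'')$ over them, we get $\rho(z,z')\le16(W(z)+W(z'))$. Now integrate, and use $\bar W\le\bar S$. $\blacksquare$

\medskip
The energy is dissipated only at the instants when particles cross. To spread this loss over the whole oscillation, we introduce the auxiliary function
$$\Psi(t,z)=\int\psi\,d\mu(z'),\qquad\psi(r,u)=\sgn(r)\,u\,\rho .$$
It is smooth, being a convolution with $\mu$. The jump of $\psi$ at $r=0$ plays the part of the jumps at the walls in [8].

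\medskip
\textbf{Lemma 4.2} \textit{We have $|\partial_v^2\Psi|\le2$. If $\delta\le\alpha/512$, then on $\supp\mu$}
\begin{equation}\label{psi}
\dot\Psi\le2D+\kappa F\partial_v\Psi+\kappa\bar D-\alpha W+\frac\alpha{64}S .
\end{equation}

\textit{Proof:} In the sense of distributions, with $\Delta_0$ the Dirac function,
$$u\,\partial_r\psi=2|u|^3\Delta_0(r)+\frac{\beta u^2}{2\rho},\qquad
\partial_u\psi=\sgn(r)\Big(\rho+\frac{u^2}\rho\Big),\qquad
\partial_u^2\psi=\sgn(r)\Big(\frac{3u}\rho-\frac{u^3}{\rho^3}\Big).$$
Thus $\rho\le\sgn(r)\partial_u\psi\le2\rho$ and $|\partial_u^2\psi|\le2$. By (\ref{model}),
$$\dot\Psi=\int\big[u\,\partial_r\psi+(a(z)-a(z'))\,\partial_u\psi\big]\,d\mu(z').$$
The first term gives at most $2D+\beta S/2$. In the second term we take the parts of $a$ separately.

The part $\kappa F(z)$ gives $\kappa F\partial_v\Psi$. The part $\kappa F(z')$ gives at most $\kappa\bar D$, by (\ref{sym}). Since $m$ is nondecreasing in $x$, we have $\sgn(r)(\Phi(m)-\Phi(m'))\ge\alpha|m-m'|$, so the attraction gives at most $-\alpha W$. Finally, $e$ gives at most $4\delta S$, and $\beta/2+4\delta\le\alpha/64$. $\blacksquare$

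\medskip
Let $A(m)=-\int_0^m\Phi$. This function vanishes at $0$ and $1$, and $A(m)\ge\alpha m(1-m)/2$. The total energy of the cloud is
$$E=\int\frac{v^2}2\,d\mu+\int A(m(t,x))\,dx .$$

\textbf{Lemma 4.3} \textit{Let $0<b\le\kappa/(8+8\kappa)$ and $\delta\le b\alpha/128$. Then $Q=E+b\bar\Psi$ satisfies}
$$0\le Q\le C\Lambda,\qquad\frac{dQ}{dt}\le-\frac\kappa4\bar D-\frac{b\alpha}{128}\bar S .$$

\textit{Proof:} Since $|\psi|\le\rho^2$ and $\iint|r|\,d\mu\,d\mu=2\int m(1-m)dx$, we have $|\bar\Psi|\le4E$. As $b\le1/8$ and $E\le C\Lambda$, the first statement follows.

The derivative of the second term of $E$ is $\int v\Phi(m)d\mu$, which cancels the work of the attraction. By (\ref{sym}), $dE/dt\le-\kappa\bar D/2+\delta\bar S$. Averaging (\ref{psi}), and using (\ref{sym}) and Lemma 4.1, we get
$$\frac{d\bar\Psi}{dt}\le(2+2\kappa)\bar D-\frac\alpha{64}\bar S .$$
Adding $b$ times this inequality to the previous one gives the second statement. $\blacksquare$

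\medskip
This lemma is not yet enough. A small mass of energetic particles can make $\bar S$ much smaller than $\sqrt Q$. So we also follow the most energetic particle.

Choose $p\in(0,1)$ with $p\Phi(0)+(1-p)\Phi(1)=0$, and put
$$\varphi(t,x)=p\int_{-\infty}^x\big(\Phi(m(t,y))-\Phi(0)\big)dy+(1-p)\int_x^\infty\big(\Phi(1)-\Phi(m(t,y))\big)dy .$$
Then $\partial_x\varphi=\Phi(m)$ and $|\partial_t\varphi|\le C\int|v|d\mu\le C\bar S$. Moreover, $\varphi$ lies between two positive constant multiples of $\int|x-x'|d\mu(z')$, and this integral is at least $|x|$. The corrected energy of one particle is
$$L(t,z)=\frac{v^2}2+\varphi(t,x)+b\Psi(t,z).$$
On the support, $v^2/2+\varphi\ge c(v^2+|x|)$ and $|\Psi|\le\max\rho^2\le(4+2\beta)\Lambda$. We now fix $b\le\kappa/(8+8\kappa)$ so small that
\begin{equation}\label{comp}
c\Lambda\le\max_{\supp\mu}L\le C\Lambda ,
\end{equation}
and we put $\delta_0=b\alpha/128$.

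\medskip
\textbf{Lemma 4.4} \textit{Let $\delta\le\delta_0$. At any point $z$ where $L(t,\cdot)$ attains its maximum over $\supp\mu(t)$,}
$$\dot L\le C(\bar D+\bar S)-c\sqrt\Lambda .$$

\textit{Proof:} We have $\dot L=\kappa vF+ve+\partial_t\varphi+b\dot\Psi$. By Lemmas 4.1 and 4.2, and since $|ve|\le\delta S$,
\begin{equation}\label{Ldot}
\dot L\le\kappa F\partial_vL+2bD+C(\bar D+\bar S)-\frac{b\alpha}{32}S .
\end{equation}
The function $L$ is convex in $v$, with $\partial_v^2L\ge1-2b\ge3/4$. Let $z=(x,v)$ be a maximum point and let $(x,w)\in\supp\mu$. Then
$$(w-v)\,\partial_vL(z)\le L(x,w)-L(z)-\tfrac38(w-v)^2\le-\tfrac38(w-v)^2 .$$
Multiplying by $|w-v|\mu(x,w)$ and integrating, we get $F\partial_vL\le-3D/8$. Since $2b\le\kappa/4$, the sum of the first two terms on the right of (\ref{Ldot}) is not positive.

It remains to bound $S(z)$ from below. Each term of $L(z)$ is at most $C\int\rho^2d\mu(z')$, and $\rho\le C\sqrt\Lambda$ on the support. By (\ref{comp}),
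$$c\Lambda\le L(z)\le C\sqrt\Lambda\,S(z),$$
so that $S(z)\ge c\sqrt\Lambda$. $\blacksquare$

\medskip
From these lemmas we obtain the following

\medskip
\textbf{Theorem 4.1} \textit{There are $\delta_0>0$ and $C_*$, depending only on $\kappa$ and $\Phi$, such that every solution of the model problem with $\delta\le\delta_0$ satisfies}
$$t_2-t_1\le C_*\sqrt{\Lambda(t_1)} .$$

\textit{Proof:} Put $H=\max_{\supp\mu}L+KQ$, where $K$ is a large constant. By (\ref{comp}) and Lemma 4.3, $c\Lambda\le H\le C\Lambda$. The support is carried by the characteristics, so the maximum rule applies. For $K$ large, the decrease of $KQ$ absorbs the term $C(\bar D+\bar S)$ of Lemma 4.4. Hence
$$\frac{dH}{dt}\le-c\sqrt H$$
for almost every $t$. Since $H(t_2)>0$, we get $t_2-t_1\le2\sqrt{H(t_1)}/c$. $\blacksquare$

\section{A cloud in a stream}

We return to equation (\ref{kin}), with $f_0=g_0+h_0$. Both terms are smooth, nonnegative and compactly supported.

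The \emph{stream} $g_0$ is fixed. We assume that it vanishes for $|v|\le v_*$, for some $v_*>0$, and that at least one of the numbers
$$J_+=\int_0^\infty w^2g_0(0,w)\,dw,\qquad J_-=\int_{-\infty}^0w^2g_0(0,w)\,dw$$
is positive. The \emph{cloud} $h_0$ is any function of a given mass $\kappa>0$ supported in the rectangle $|x|\le\sigma^2$, $|v|\le\sigma$, where $\sigma$ is small. We take $v^*$ independent of $\sigma$.

Let $g$ and $h$ solve the linear transport equation with the force $F[f]$ and the initial data $g_0$ and $h_0$. Then $f=g+h$, and (\ref{rep}) holds for $g$ and for $h$, with the same exponent. Let $y(t,x)\in[0,\kappa]$ be the mass of $h$ to the left of $x$. Put $v_1=v_*e^{-\kappa}/2$ and $t_1=9\sigma^2/v_1$.

\medskip
\textbf{Lemma 5.1} \textit{Let $B>0$, and let $\sigma$ be small enough, depending on $g_0$, $\kappa$ and $B$. For $t_1\le t<\min(T^*,B\sigma)$ we have, on $\supp h(t)$,}
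\begin{equation}\label{shadow}
F[g]=J_+e^{-y}-J_-e^{-(\kappa-y)}+O(\sigma),
\end{equation}
\textit{where the constant in $O(\sigma)$ depends only on $g_0$, $\kappa$ and $B$. If $t_1<T^*$, then $\supp h(t_1)$ lies in the rectangle $|x|\le2\sigma^2$, $|v|\le2\sigma$.}

\medskip
\textit{Proof:} We work first on the largest time interval, starting at $0$ and contained in $[0,\min(T^*,B\sigma))$, on which
\begin{equation}\label{boot}
\|g(t)\|_\infty\le2e^{2\kappa}\|g_0\|_\infty .
\end{equation}
There $F[g]$ and $R[g]$ are bounded for $|v|\le2e^\kappa v^*$, uniformly in $\sigma$. The force $F[h]$ does not increase the largest speed in the cloud. So, by the maximum rule, on $\supp h(t)$
\begin{equation}\label{slow}
|v|\le\sigma+Ct=O(\sigma),\qquad|x|\le\sigma^2+(\sigma+Ct)t .
\end{equation}

Consider a piece of a characteristic $(X,V)$ on which $v_1/2\le V\le2e^\kappa v^*$, and put $Y(t)=y(t,X(t))$. This characteristic is faster than every particle of the cloud. Therefore
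$$\dot Y=\int(V-w)h(t,X,w)\,dw=R[h]\ge0,\qquad F[h]=-(V+O(\sigma))\,\dot Y .$$
Thus the derivative of $Ve^Y$ is $O(\sigma)\dot Y+O(1)$. For any two times $s\le t$ on this piece,
\begin{equation}\label{inv}
V(t)e^{Y(t)}=V(s)e^{Y(s)}+O(\sigma),\qquad\int_s^tR[f]=Y(t)-Y(s)+O(\sigma).
\end{equation}
These estimates do not involve the density of the cloud. The same formulas hold for negative velocities, with $\kappa-y$ in place of $y$.

By (\ref{inv}) and continuity, the characteristics which start in $\supp g_0$ keep $|V|>v_1$. By (\ref{rep}), we then have $\|g(t)\|_\infty\le e^{2\kappa+O(\sigma)}\|g_0\|_\infty$. This improves (\ref{boot}), so (\ref{boot}) holds for all $t<\min(T^*,B\sigma)$. The last statement of the lemma now follows from (\ref{slow}).

Let $t\ge t_1$, let $(x,v)\in\supp h(t)$, and put $y=y(t,x)$. Take $v_1\le w\le v^*$, and follow the characteristic through $(t,x,w)$ backward in time. Since $Y$ is nondecreasing, (\ref{inv}) shows that its velocity stays in $[v_1/2,2e^\kappa v^*]$. So $X(0)=O(\sigma)$, and by (\ref{slow})
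$$X(0)\le x-v_1t/2\le\sigma^2-v_1t/4<-\sigma^2 .$$
Thus it starts to the left of the cloud, and $Y(0)=0$. As $g_0$ is Lipschitz, (\ref{rep}) and (\ref{inv}) give
$$g(t,x,w)=e^{2y}g_0(0,we^y)+O(\sigma).$$
For $0<w<v_1$ and for $w>v^*$, both $g(t,x,w)$ and $g_0(0,we^y)$ vanish. Hence
$$\int_0^\infty w^2g(t,x,w)\,dw=J_+e^{-y}+O(\sigma).$$
In the same way, the integral over $w<0$ equals $J_-e^{-(\kappa-y)}+O(\sigma)$. Since $v=O(\sigma)$, we have $F[g](t,x,v)=\int|w|w\,g(t,x,w)\,dw+O(\sigma)$, and (\ref{shadow}) follows. $\blacksquare$

\medskip
\textbf{Theorem 5.1} \textit{For every stream $g_0$ and every $\kappa>0$ there are $B$ and $\sigma_0>0$ with the following property. If $\sigma<\sigma_0$, then for every cloud $h_0$ the solution of (\ref{kin}) with the initial data $g_0+h_0$ satisfies}
$$T^*\le B\sigma,\qquad\sup_{t<T^*}\|f(t)\|_\infty=\infty .$$

\textit{Proof:} Put
$$P(m)=J_+e^{-\kappa m}-J_-e^{-\kappa(1-m)},\qquad\Phi=\int_0^1P-P .$$
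Then $\Phi'>0$ and $\int_0^1\Phi=0$. Take $\delta_0$ and $C_*$ from Theorem 4.1, and put $B=5C_*+2$. Suppose that $T^*>B\sigma$.

Let $x_c(t)$ and $v_c(t)=\dot x_c(t)$ be the position and the velocity of the center of mass of $h$. Put
$$\mu(t,x,v)=\kappa^{-1}h(t,x+x_c,v+v_c).$$
We have $\iint F[h]h=0$, and $y/\kappa$ is uniformly distributed under $h/\kappa$. So Lemma 5.1 gives $\dot v_c=\int_0^1P+O(\sigma)$ for $t_1\le t\le t_2=(B-1)\sigma$. On this interval $\mu$ therefore solves (\ref{model}) with $|e|=O(\sigma)$ on its support, and $|e|\le\delta_0$ if $\sigma$ is small.

By Lemma 5.1, $\Lambda(t_1)\le20\sigma^2$. Theorem 4.1 now gives $t_2-t_1\le5C_*\sigma$, that is, $\sigma\le t_1=9\sigma^2/v_1$. This is false for small $\sigma$. Hence $T^*\le B\sigma$, and the second statement follows from Lemma 2.1. $\blacksquare$

\medskip
\textbf{Corollary 5.1} \textit{Among smooth, nonnegative, compactly supported initial data:}

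(i) \textit{for every $M>0$ there are data of mass $M$ with $T^*<\infty$;}

(ii) \textit{for every $f_0$ and $\delta>0$ there are data within $\delta$ of $f_0$ in $L^1$ for which $T^*<\delta$;}

(iii) \textit{for every $k$ and $\delta>0$ there are data, supported in $|v|\le1$, with $\|f_0\|_{L^1}+\|f_0\|_{C^k}<\delta$ and $T^*<\infty$.}

\medskip
\textit{Proof:} For (i), take a stream and a cloud of mass $M/2$ each.

For (ii), cut $f_0$ off in a thin strip around $v=0$, and add a small bump centered at $(0,1)$. This gives a stream within $\delta/2$ of $f_0$. Then take $\kappa=\delta/4$ and $\sigma$ small.

For (iii), take data as in (i), with $M<\delta/2$ and velocities in $[-1,1]$. If $f$ is a solution, then so is $\lambda f(\lambda t,\lambda x,v)$. It has the same mass, and the $C^k$ norm of its initial value tends to zero as $\lambda\downarrow0$. $\blacksquare$

\medskip
\textbf{Remark:} The data in (iii) have a long support in $x$, so there is no conflict with global existence for small data of a given support. For $M<1$ the particle system is almost surely defined for all time, by Lemma 3.1. The blow-up of its limit is therefore a different phenomenon from inelastic collapse. We have not proved that the whole cloud shrinks to a point at time $T^*$, since a part of it may become singular first. We also do not describe the particle system after $T^*$.

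\section*{References}

[1] M.Agueh, Local existence of weak solutions to kinetic models of granular media, \textit{Arch. Ration. Mech. Anal.}, \textbf{221}, 917--959, 2016.

[2] M.Agueh, G.Carlier, R.Illner, Remarks on a class of kinetic models of granular media: asymptotics and entropy bounds, \textit{Kinet. Relat. Models}, \textbf{8}, 201--214, 2015.

[3] D.Benedetto, E.Caglioti, The collapse phenomenon in one-dimensional inelastic point particle systems, \textit{Physica D}, \textbf{132}, 457--475, 1999.

[4] D.Benedetto, E.Caglioti, M.Pulvirenti, A kinetic equation for granular media, \textit{RAIRO Mod\'el. Math. Anal. Num\'er.}, \textbf{31}, 615--641, 1997; erratum, \textbf{33}, 439--441, 1999.

[5] N.Boers, P.Pickl, On mean field limits for dynamical systems, \textit{J. Stat. Phys.}, \textbf{164}, 1--16, 2016.

[6] J.-M.Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, \textit{Journ\'ees \'Equations aux d\'eriv\'ees partielles}, 1987.

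[7] J.A.Carrillo, R.Shu, L.Wang, W.Xu, To blow-up or not to blow-up for a granular kinetic equation, \textit{Physica D}, 2024.

[8] M.Freidlin, W.Hu, On stochasticity in nearly-elastic systems, arXiv:1203.5468, 2012.

[9] M.Hauray, Mean field limit for the one dimensional Vlasov--Poisson equation, \textit{S\'eminaire Laurent Schwartz}, 2012--2013.

[10] S.McNamara, W.R.Young, Kinetics of a one-dimensional granular medium in the quasielastic limit, \textit{Phys. Fluids A}, \textbf{5}, 34--45, 1993.

[11] L.Spitzer, The dynamics of the interstellar medium. II. Radiation pressure, \textit{Astrophys. J.}, \textbf{94}, 232--244, 1941.

[12] C.Villani, Mathematics of granular materials, \textit{J. Stat. Phys.}, \textbf{124}, 781--822, 2006.

\end{document}
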